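# The Delfino–Viti formula from a discrete holomorphic observable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ang, Cai, Sun and Wu proved the Delfino–Viti formula for the three-point connectivity of critical percolation using Liouville quantum gravity and the DOZZ formula. We give a short proof that uses neither. We twist the observable behind Cardy's formula by the monodromy of a hypergeometric equation and identify its scaling limit. This gives a shift equation for the three-point function, which Koebe's and Liouville's theorems then solve.

## 1. Statement and background

Colour the hexagons centred at $\delta(\mathbb Z+e^{i\pi/3}\mathbb Z)$ open or closed by independent fair coins. Let $P_m^\delta$ be the probability that $m$ given points lie in one open cluster. Let $\pi_\delta$ be the probability that an open path joins $0$ to the unit circle. Camia [Ca] proved that $P_m=\lim_{\delta\to0}\pi_\delta^{-m}P^\delta_m$ exists in $(0,\infty)$, and that

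$$R=\frac{P_3(z_1,z_2,z_3)}{\sqrt{P_2(z_1,z_2)P_2(z_1,z_3)P_2(z_2,z_3)}}$$

does not depend on the points. We therefore fix $(z_1,z_2,z_3)=(0,1,e^{i\pi/3})$ and take $1/\delta\in\mathbb N$.

Put $b=2/\sqrt6$, $Q=b+1/b$ and $\Upsilon(s)=1/(\Gamma_b(s)\Gamma_b(Q-s))$, where $\Gamma_b$ is Barnes' double gamma function. Define

$$U(s)=\Upsilon\Big(\frac Q2+\frac s{2b}\Big),\qquad T(x_1,x_2,x_3)=\prod_{\pm,\pm}U(x_1\pm x_2\pm x_3),$$

$$\mathsf C(x_1,x_2,x_3)=T(x_1,x_2,x_3)\left(\frac{T(\frac13,\frac13,\frac13)}{\prod_iT(x_i,x_i,\frac13)}\right)^{1/2}.$$

This is the imaginary DOZZ constant $C_b^{\rm ImDOZZ}(\hat\alpha_1,\hat\alpha_2,\hat\alpha_3)$ at $\hat\alpha_i=(\frac13-x_i)/(2b)$. Indeed, the nonconstant $\Upsilon$ factors are the same, and both expressions equal $1$ when $\hat\alpha_1=\hat\alpha_2$ and $\hat\alpha_3=0$. The value $x=\frac12$ corresponds to $\hat\alpha=\frac1{4b}-\frac b2$.

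**Theorem 1 (Delfino–Viti formula).** $R=\sqrt2\,\mathsf C(\frac12,\frac12,\frac12)\approx1.022$.

We deduce this from a formula for whole-plane CLE$_6$. A loop *surrounds* $z$ if it has nonzero winding number around $z$. It *separates* two points if it surrounds exactly one of them. Write $V(\ell,z)$ for the component of $\hat{\mathbb C}\setminus\ell$ containing $z$, and $\mathrm{CR}(\ell,z)$ for its conformal radius from $z$. Among the loops separating $z_i$ from both other points, let $\eta_i$ be the one with the largest $V(\cdot,z_i)$. Set

$$n(x)=2\cos\pi x,\qquad \lambda(x)=\frac1{12}-\frac{3x^2}4,\qquad L(x)=b^{x/2}\,\frac{\Gamma(x)\,\Upsilon(x/b)}{\Gamma(1-3x/2)},$$

$$Z(x_1,x_2,x_3)=\mathbb E\prod_{i=1}^3n(x_i)\,\mathrm{CR}(\eta_i,z_i)^{\lambda(x_i)}.$$

**Theorem 2.** If $|\mathrm{Re}\,x_i|<\frac12$ for each $i$, then

$$Z(x_1,x_2,x_3)=\frac{T(x_1,x_2,x_3)}{T(\frac13,\frac13,\frac13)}\prod_{i=1}^3\frac{L(\frac13)}{L(x_i)}.$$

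**Previous work.** Theorem 1 was predicted in [DV]. It is the headline result, Theorem 1.1, of Ang, Cai, Sun and Wu [ACSW], and Theorem 2 is the case $\kappa=6$ of their conformal radius formula. Their proof of Theorem 1 is the only one I know. It uses:

- the DOZZ and FZZ formulae of Liouville theory;
- conformal welding of generalized quantum disks, with the exact constants from [ACSW2];
- the Lévy process description of CLE on Liouville quantum gravity;
- the Miller–Schoug gasket measure and its identification with the limit of counting measure.

The probabilistic part of the later paper [A+] also goes through Liouville theory. Miller and Werner [MW] recently proposed replacing such arguments by explicit solutions of SLE martingale equations. Their worked examples are the backbone exponent and annulus crossings.

**What is new.** We prove Theorem 1 in full without any of the four ingredients above, and without solving a partial differential equation. The new object is the matrix-valued observable of Section 3. The method is specific to percolation: I do not reprove the further theorems of [ACSW] on CLE$_\kappa$ for general $\kappa$.

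**Borrowed ideas.** The untwisted observable and its cancellation in triples are due to Smirnov [Sm] and Khristoforov–Smirnov [KS]. Twisting by monodromy was used for double dimers in [Ke] and for the Ising model in [CHI]. Extracting a shift equation from a hypergeometric four-point function is Teschner's idea [Te]. The quantity $Z$ comes from [ACSW], and the coupling in Section 7 is that of [GPS, Ca].

## 2. Preliminaries

On the lattice, a *loop* is an interface between open and closed hexagons. We use the following standard results.

**(P1)** The RSW, FKG and BK inequalities hold. For each $\varepsilon>0$, an annulus with radii $\delta/2\le s<r$ has a monochromatic crossing with probability at most $C_\varepsilon(s/r)^{5/48-\varepsilon}$ [LSW2].

**(P2)** In the plane, and in the unit disc $\mathbb D$ with closed boundary, the loops converge in law to nested CLE$_6$. Macroscopic loops are matched one to one and converge uniformly as curves. With one open and one closed boundary arc, the interface and the loops converge jointly to chordal SLE$_6$ and independent CLE$_6$'s in its complementary components [Sm, CN]. Until it disconnects $0$ from its target, chordal SLE$_6$ is a time change of radial SLE$_6$ [LSW1].

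**(P3)** CLE$_6$ is conformally invariant, and whole-plane CLE$_6$ is Möbius invariant. List the loops surrounding $z$ from the outside in, and choose one, $\ell$, by a stopping rule. Given $\ell$ and the loops outside $V(\ell,z)$, the loops inside form a CLE$_6$ in $V(\ell,z)$ [Sh, GMQ].

**(P4)** The outermost loop $\ell_1$ around $0$ of CLE$_6$ in $\mathbb D$ satisfies $\mathbb E\,\mathrm{CR}(\ell_1,0)^{\lambda(x)}=1/n(x)$ for $0\le x<\frac12$ [SSW].

Note that $\lambda(\frac13)=0$, $n(\frac13)=1$, $\lambda(\frac12)=-\frac5{48}$ and $n(\frac12)=0$.

Let $B_i=B(z_i,r_i)$ with $r_i\le\frac14$. The *cutoff loop* $\zeta_i$ is the outermost loop around $z_i$ that is contained in $B_i$. Put

$$Y_i=\mathrm{CR}(\zeta_i,z_i)^{\lambda(x_i)},$$

with $Y_i=0$ on the lattice if there is no such loop. The $Y_i$ are independent.

Almost surely no CLE loop passes through a given point (by RSW), and no loop around $z_i$ has maximal distance exactly $r_i$ from $z_i$ (by scale invariance). So the lattice $\zeta_i$ converges to the continuum one. Its conformal radius converges too, by Carathéodory's kernel theorem.

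**Lemma 3.** The following hold uniformly in small $\delta$, and hence for CLE$_6$.

(a) For $r>0$, the number of loops of diameter at least $r$ that meet $B(0,2)$ has bounded exponential moments of every order.

(b) If $\frac13\le x_i<\frac12$, then $\|Y_i\|_{L^p}\le Cr_i^{\lambda(x_i)}$ for some $p>1$.

*Proof.* (a) Take $r\le1$ and $s\ll r$. For $y\in s\mathbb Z^2\cap B(0,4)$, let $N_y$ be the maximal number of disjoint monochromatic crossings of $B(y,2s)\setminus B(y,s)$. By RSW and BK, $\mathbb Ee^{\theta N_y}\le C$ for a universal $\theta>0$. The $N_y$ split into $100$ families of independent variables, so Hölder's inequality gives $\mathbb E\exp(\frac\theta{100}\sum_y N_y)\le C(s)$.

Distinct loops are outer boundaries of distinct clusters. Each loop we count therefore contributes at least $cr/s$ to $\sum_y N_y$. Since $s$ is arbitrary, (a) follows.

(b) The cluster bordering $\zeta_i$ from outside is not contained in $B_i$. So $\mathrm{CR}(\zeta_i,z_i)<s$ forces a monochromatic crossing from radius $s$ to radius $r_i$. Apply (P1), using $\lambda(x_i)>-\frac5{48}$. ∎

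The next lemma allows us to move the cutoff.

**Lemma 4.** Let $0<x<\frac12$. Let $\ell_1,\ell_2,\dots$ be the loops around $z$ of a CLE$_6$ in a simply connected domain $V$, listed from the outside in. Let $\ell_J$ be the first one contained in a given disc about $z$. Then

$$\mathbb E\big[n(x)^J\,\mathrm{CR}(\ell_J,z)^{\lambda(x)}\big]=\mathrm{CR}(V,z)^{\lambda(x)}.$$

*Proof.* By (P3) and (P4), $M_j=n(x)^j\mathrm{CR}(\ell_j,z)^{\lambda(x)}$ is a martingale with this mean, and $\|M_j\|_{L^p}\le C^j$ for some $p>1$. Mapping $V$ to $\mathbb D$ and using Lemma 3(a), we see that $\mathbb P(J>j)$ decays faster than any exponential. Hence $\mathbb E[M_j;J>j]\to0$, and optional stopping applies. ∎

In the plane, let $J_i-1$ be the number of loops that separate $z_i$ from both other points and are not contained in $B_i$. Sending one of the other points to $\infty$ shows that (P3) applies to $\eta_i$. Apply Lemma 4 in $V(\eta_i,z_i)$ whenever $\eta_i\not\subset B_i$, for one $i$ at a time. For $0<x_i<\frac12$ this gives

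$$Z(x_1,x_2,x_3)=\mathbb E\prod_{i=1}^3n(x_i)^{J_i}\,Y_i. \tag{1}$$

The domain $V(\eta_i,z_i)$ omits the other two points. Koebe's theorem, applied after the map $w\mapsto1/(w-z_j)$ with $j\ne i$, gives

$$\mathrm{CR}(\eta_i,z_i)\le4. \tag{2}$$

By (1), (2) and Lemma 3, the expectation defining $Z$ converges absolutely when all $|\mathrm{Re}\,x_i|<\frac12$. There $Z$ is holomorphic, symmetric, and even in each variable. Also $Z(\frac13,\frac13,\frac13)=1$.

## 3. The observable

Write $\tilde x=\frac23-x$. We construct the observable for real $x_i\in(\frac13,\frac12)$. Put

$$a_i=\tfrac16-\tfrac{x_i}2<0,\qquad a_i^*=\tfrac16+\tfrac{x_i}2<\tfrac12 .$$

We treat two geometries together. In each, every point $w$ other than a puncture carries a Hermitian space $\mathcal S_w$ of holomorphic germs. Analytic continuation $H_\gamma$ along any path $\gamma$ is unitary.

**Sphere.** The domain is $\Omega=\mathbb C$, with punctures $z_1,z_2,z_3$. The space $\mathcal S_w$ consists of the solutions of Riemann's hypergeometric equation with exponents $a_i,a_i^*$ at $z_i$. The six exponents sum to $1$, as required, and $\infty$ is a regular point.

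The angles $\pi x_i$ are acute and sum to more than $\pi$, so they are the angles of a spherical triangle. By Schwarz's classical theorem, the conformal map onto this triangle is a ratio of two solutions, and the monodromy acts on this ratio by rotations of the sphere. The monodromy determinants have modulus $1$. So declaring these two solutions orthonormal makes continuation unitary.

**Disc.** The domain is $\Omega=\overline{\mathbb D}$, and only $i=1$ occurs. We use the edges of the hexagons centred in $\mathbb D$, and declare all other hexagons closed. The space $\mathcal S_w$ is spanned by $w^{a_1}$, each branch having norm $1$. The punctures are $z_1=0$ and $\infty$.

In both cases the counterclockwise monodromy $H$ around $z_i$ is unitary, with eigenvalues among $e^{i\pi/3}e^{\pm i\pi x_i}$. Therefore

$$e^{-i\pi/3}H+e^{i\pi/3}H^{-1}=n(x_i)\,\mathrm{Id}. \tag{3}$$

### Loop weights

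Let $\ell$ be a simple loop avoiding $w$. Call the side of $\ell$ on the sphere that contains $w$ the *near side*, and orient $\ell$ with that side on its right. Let $H_\ell$ be continuation from $w$ to $\ell$ within the near side, once around $\ell$, and back the same way. Define

$$W_\ell=e^{-i\pi/3}H_\ell+e^{i\pi/3}H_\ell^{-1}.$$

This is a self-adjoint operator on $\mathcal S_w$ of norm at most $2$. There are three cases.

1. One side contains no puncture. Then $W_\ell=1$.
2. The far side contains $z_i$ and no other puncture. Then $W_\ell=n(x_i)\in(0,1)$, by (3).
3. The near side contains $z_i$ and no other puncture. We then call $\ell$ a *channel loop*. The punctured near side is an annulus, so $H_\ell$ is independent of the connecting path and commutes with continuation inside the near side.

Two disjoint channel loops have nested near sides, because their far sides share a puncture. So they have the same $W_\ell$. In particular, the weights of disjoint loops commute.

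Homotopic simple loops are isotopic, so $W_\ell$ depends only on the free homotopy class of $\ell$ in the complement of $w$ and the punctures. This defines $W_\ell$ for CLE loops, and makes it stable under the convergence in (P2).

### Definition

Let $w\ne w'$ be midpoints of edges of the hexagonal lattice, outside the discs $\overline{B_i}$. Join them by a simple lattice path $\gamma_0$. Let $\partial\omega$ be the set of interfaces of the colouring $\omega$, and put

$$\xi=\partial\omega\oplus\gamma_0,$$

where $\oplus$ is symmetric difference of sets of half-edges. Changing $\gamma_0$ amounts to flipping a fixed finite set of colours, so the law of $\xi$ does not depend on $\gamma_0$.

The configuration $\xi$ is a disjoint union of loops and a path $\gamma$ from $w$ to $w'$. Taking $\gamma_0$ outside the $B_i$ shows that its cutoff loops have their usual law. Define

$$X(\xi)=H_\gamma\prod_\ell W_\ell\prod_iY_i,\qquad F^\delta(w,w')=\mathbb E\,X(\xi)\ \in\mathrm{Hom}(\mathcal S_w,\mathcal S_{w'}).$$

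The first product runs over the loops of $\xi$, including the $\zeta_i$ but omitting the loops inside them. Reversing $\gamma$ gives

$$F^\delta(w',w)=F^\delta(w,w')^*. \tag{4}$$

If $k$ is the number of channel loops, then $\|X\|\le2^k\prod_i Y_i$. A channel loop meets $B(0,2)$ and has diameter at least $d=\min(1,\min_i|w'-z_i|)$.

Any given family of loops is at most as likely to occur in $\xi$ as in $\partial\omega$. Indeed, if it can occur in $\xi$, we may choose $\gamma_0$ disjoint from it. So the factorial moments of $k$ are bounded by those of the count in Lemma 3(a). By Hölder's inequality, for some $p>1$,

$$\|X\|_{L^p}\le C(d)\prod_ir_i^{\lambda(x_i)}. \tag{5}$$

From now on, spaces $\mathcal S_w$ at nearby points are identified by continuation.

**Lemma 5.** Let $v$ be a vertex away from $w'$ and the $B_i$, with adjacent midpoints $p_0,p_1,p_2$ in counterclockwise order. Let $\tau=e^{2\pi i/3}$. Then

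$$\sum_{j=0}^2\tau^jF^\delta(p_j,w')=0.$$

*Proof.* Couple configurations $\xi_j$ with endpoints $p_j,w'$ so that $\xi_j\oplus[p_j,v]$ is the same configuration for all $j$. In that configuration $v$ has degree $1$ or $3$.

If the degree is $1$, the three weights $X(\xi_j)$ are equal, and $1+\tau+\tau^2=0$.

If the degree is $3$, one branch leads to $w'$ and the other two form a loop $\ell$. After relabelling cyclically, the first branch goes through $p_0$. Then $\xi_0$ contains $\ell$, oriented $p_2\to v\to p_1$, and a path $\gamma$ from $p_0$. In $\xi_1$ the path runs forwards around $\ell$ and then follows $\gamma$. In $\xi_2$ it runs backwards around $\ell$ and then follows $\gamma$. All other loops and the $Y_i$ are common to the three configurations. Writing $\Pi$ for their contribution,

$$\sum_j\tau^jX(\xi_j)=H_\gamma\big(W_\ell+\tau H_\ell+\tau^2H_\ell^{-1}\big)\Pi=0 .\qquad∎$$

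**Proposition 6.** As $\delta\to0$, $F^\delta$ converges locally uniformly to a continuous function $F$. In the interior of $\Omega$ it is holomorphic in $w$ and antiholomorphic in $w'$. On the diagonal it is the CLE$_6$ expectation

$$F(w,w)=\mathbb E\Big[\prod_\ell W_\ell\prod_iY_i\Big]. \tag{6}$$

It does not depend on the radii $r_i$, so it is defined for all $w,w'\in\Omega$ other than the punctures.

*Proof.* We first prove equicontinuity in $w$ at each point $w_1$. If $w_1\in\partial\mathbb D$ in the disc case, we represent it by the midpoint of a boundary edge.

Let $|w_2-w_1|\le\varepsilon$ with $\delta\ll\varepsilon$, and join $w_1$ to $w_2$ by a lattice path $\sigma$ of diameter $O(\varepsilon)$. If $\xi$ has endpoints $w_1,w'$, then $\xi\oplus\sigma$ has the correct law for endpoints $w_2,w'$. By (5), it suffices to show that $X(\xi)=X(\xi\oplus\sigma)$ with probability tending to $1$ as $\varepsilon\to0$, uniformly in $w'$ and $\delta$.

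*Case 1: $|w'-w_1|\le\sqrt\varepsilon$.* Take $\gamma_0$ of diameter $O(\sqrt\varepsilon)$, and fix a small ball about $w_1$ that misses the $B_i$. By RSW, with high probability $\omega$ has a closed circuit in this ball surrounding $\gamma_0\cup\sigma$. Inside the circuit, the path and all loops have weight $1$. Outside it, both configurations equal $\partial\omega$. So both weights equal the product $\prod W_\ell\prod Y_i$ computed for $\partial\omega$.

*Case 2: $|w'-w_1|>\sqrt\varepsilon$.* Condition on the initial piece $\gamma_1$ of $\gamma$, up to its exit from $B(w_1,\sqrt\varepsilon/2)$. Choose $\gamma_0$ to follow $\gamma_1$ and then avoid $B'=B(w_1,\sqrt\varepsilon/4)$. The conditioning says exactly that $\partial\omega$ uses no edge of $\gamma_1$. Equivalently, all hexagons along $\gamma_1$ have one colour.

If $w_1$ is interior, then $B'\subset\Omega$ for small $\varepsilon$. If $w_1$ is on the boundary, that colour is closed, like the exterior. In either case, RSW and monotonicity give with high probability a circuit of that colour in $B'$ surrounding $\sigma$.

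On this event, adding $\sigma$ only rearranges $\gamma_1$ and some loops inside the circuit. The result is a path from $w_2$ to the tip of $\gamma_1$ together with some loops, all in a small ball free of punctures. So the weight is unchanged.

By (4) and Arzelà–Ascoli, continuous subsequential limits $F$ exist. Case 1, (P2) and (5) give (6).

Lemma 5 says that the midpoint Riemann sum for $\oint F^\delta\,dw$ vanishes around each face of the triangular lattice away from $w'$ and the $B_i$. Summing over faces and applying Morera's theorem, $F$ is holomorphic in $w\neq w'$. By continuity it is holomorphic at $w'$ too. By (4) it is antiholomorphic in $w'$.

Such a function is determined by its diagonal values, so the limit is unique. Finally, Lemma 4 applied inside $\zeta_i$ shows that (6) does not change when $B_i$ is shrunk. ∎

## 4. Computing the limit

Inner products are linear in the first argument.

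**Proposition 7.** On the sphere there is a constant $K$ such that

$$\langle F(w,w')u,v\rangle=K\,u(w)\,\overline{v(w')}\qquad(u\in\mathcal S_w,\ v\in\mathcal S_{w'}).$$

*Proof.* Fix $w'$ and $v$. A solution is determined by its value and derivative at $w$, so

$$\langle F(w,w')u,v\rangle=\alpha(w)\,u(w)+\beta(w)\,\partial u(w).$$

Here $\alpha$ is a single-valued holomorphic function and $\beta\,\partial$ is a single-valued holomorphic vector field. By (5), $F$ is bounded near $w=\infty$, so both extend holomorphically to $\infty$.

Near $z_j$, take all radii equal to $|w-z_j|/2$ in (5). Since $\sum_i\lambda(x_i)>-\frac12$, we get $\|F\|\le C|w-z_j|^{-1/2}$. Let $u$ be the Frobenius solution at $z_j$ with exponent $a_j$ or $a_j^*$. Its norm does not depend on $w$, and its exponent is less than $\frac12$. Hence the single-valued function $\alpha+\beta\,\partial u/u$ is $o(|w-z_j|^{-1})$, and so it is holomorphic at $z_j$.

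Subtracting the functions for the two exponents shows that $\beta(w)\big(x_j/(w-z_j)+O(1)\big)$ is holomorphic at $z_j$. So $\beta$ vanishes at $z_j$, and $\alpha$ is holomorphic there.

A holomorphic vector field on the sphere with three zeros is zero. Thus $\beta=0$, and $\alpha$ is constant in $w$. The symmetry (4) gives the dependence on $w'$ and $v$. ∎

In the disc we drop the index $1$. Let $\ell_1,\ell_2,\dots$ be the loops around $0$, and let $k$ be the number of them that also surround $w$. These $k$ loops are the channel loops. They are oriented clockwise, so each has weight

$$2\cos(\tfrac\pi3+2\pi a)=n(\tilde x). \tag{7}$$

By (6) and Lemma 4,

$$F(w,w)=\mathbb E\big[n(\tilde x)^k\,n(x)\,\mathrm{CR}(\ell_{k+1},0)^{\lambda(x)}\big]. \tag{8}$$

By rotation invariance this is a function $G(|w|^2)$. For $|w|=1$ we have $k=0$, so $G(1)=1$.

**Proposition 8.** $G(s)=c(x)\,s^a\,{}_2F_1(2a,\frac13;1-x;s)$, where

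$$c(x)=\frac{\Gamma(\frac23)\,\Gamma(\tilde x)}{\Gamma(\frac13)\,\Gamma(1-x)} .$$

*Proof.* Write $w=e^t$ and $w'=e^{t'}$, and use $e^{at}$ as the basis of $\mathcal S_w$. Then $F$ becomes a scalar function of $t,t'$ in the closed left half-plane. By rotation invariance, $(\partial_t-\partial_{\bar t'})F$ vanishes on the diagonal, and hence everywhere. So $F=\Phi(t+\bar t')$, where $\Phi$ is holomorphic in the left half-plane, continuous up to the boundary, and satisfies

$$\Phi(t+2\pi i)=e^{2\pi ia}\Phi(t).$$

Take $w=e^{i\varphi}$ and $w'=1$, with $0<\varphi<2\pi$. Choosing $\gamma_0$ along the boundary shows that $\xi$ is the interface configuration with one open and one closed boundary arc. There are no channel loops. By (P2), (5) and Lemma 4,

$$\Phi(i\varphi)=\mathbb E\big[H_\gamma\,\mathrm{CR}(\mathbb D\setminus\gamma,0)^{\lambda(x)}\big],$$

where $\gamma$ is chordal SLE$_6$. The factor $H_\gamma$ is $1$ or $e^{2\pi ia}$, according to the side on which $\gamma$ passes $0$.

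In radial time, the conformal angle between the tip and the target is a diffusion on $(0,2\pi)$ with generator $3\partial_\varphi^2+\cot(\varphi/2)\,\partial_\varphi$. Its exit time is $-\log\mathrm{CR}(\mathbb D\setminus\gamma,0)$, and its exit point determines $H_\gamma$. By the Feynman–Kac formula, $h(\varphi)=\Phi(i\varphi)$ solves

$$3h''+\cot(\varphi/2)\,h'=\lambda(x)\,h .$$

Solutions of this equation are analytic, so by boundary uniqueness $\Phi$ solves the continued equation in the half-plane. With $s=e^t$ and $D=s\partial_s$, and using $\lambda(x)=3aa^*$, it reads

$$(D-a)(D-a^*)\Phi=s\,(D+a)(D+a^*)\Phi .$$

Since $a^*-a\notin\mathbb Z$, the solutions with monodromy $e^{2\pi ia}$ are the multiples of $s^a\,{}_2F_1(2a,\frac13;1-x;s)$. The constant follows from $G(1)=1$ and Gauss's formula

$${}_2F_1(A,B;C;1)=\frac{\Gamma(C)\,\Gamma(C-A-B)}{\Gamma(C-A)\,\Gamma(C-B)}.\qquad∎$$

## 5. The shift equation

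**Proposition 9.** Let

$$S(x_1,x_2,x_3)=\frac{\Gamma(x_1)\,\Gamma(x_2)\,Z(x_1,x_2,x_3)}{\prod_\pm\Gamma\big(\frac16+\frac{x_1+x_2\pm x_3}2\big)} .$$

Then $S(x_1,x_2,x_3)=S(\tilde x_1,\tilde x_2,x_3)$ whenever $\frac16<\mathrm{Re}\,x_1,\mathrm{Re}\,x_2<\frac12$ and $|\mathrm{Re}\,x_3|<\frac12$.

*Proof.* Start with real $x_i\in(\frac13,\frac12)$, on the sphere. Let $u_i=(w-z_i)^{a_i}(1+O(w-z_i))$ be the Frobenius solution at $z_i$. We compute the constant $K$ of Proposition 7 at two different punctures. At $z_1$,

$$K=\lim_{w\to z_1}|w-z_1|^{-2a_1}\langle F(w,w)u_1,u_1\rangle. \tag{9}$$

Let $\zeta_i,J_i,Y_i$ refer to the radii $r_i=\frac14$. Put $V=V(\zeta_1,z_1)$, and let $\psi:V\to\mathbb D$ be conformal with $\psi(z_1)=0$. Evaluate $\langle F(w,w)u_1,u_1\rangle$ by (6), using at $z_1$ a smaller disc that misses $w$. Condition on $\zeta_1$ and the loops outside $V$.

Suppose $w\notin V$. The loops around $z_1$ in $V$ have weight $n(x_1)$. By Lemma 4, the conditional expectation is at most $\|u_1\|^2\,2^{J_1+J_2+J_3}Y_1Y_2Y_3$ in modulus. This is integrable by Lemma 3. Since $a_1<0$, this case contributes nothing to (9).

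Suppose $w\in V$. The channel loops are the $J_1$ loops from $\eta_1$ to $\zeta_1$, together with the loops in $V$ that surround both $z_1$ and $w$. For each of them, $H_\ell$ is clockwise continuation around $z_1$ within $B_1$. So each multiplies $u_1$ by $n(\tilde x_1)$, as in (7). By Lemma 4, (8) and conformal invariance, the conditional expectation is

$$\|u_1\|^2\,G(|\psi(w)|^2)\;n(\tilde x_1)^{J_1}Y_1\prod_{i=2,3}n(x_i)^{J_i}Y_i .$$

Almost surely $w\in V$ once $w$ is close enough to $z_1$, and Proposition 8 gives

$$|w-z_1|^{-2a_1}\,G(|\psi(w)|^2)\longrightarrow c(x_1)\,\mathrm{CR}(\zeta_1,z_1)^{-2a_1}.$$

The left side is uniformly bounded, because $G(s)\le Cs^{a_1}$ and, by Schwarz's lemma, $|\psi(w)|\ge4|w-z_1|$. Also $\lambda(x_1)-2a_1=\lambda(\tilde x_1)$. Dominated convergence and (1) now give the first equality below, and the same argument at $z_2$ gives the second:

$$K=c(x_1)\,\|u_1\|^2\,Z(\tilde x_1,x_2,x_3)=c(x_2)\,\|u_2\|^2\,Z(x_1,\tilde x_2,x_3). \tag{10}$$

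It remains to compare the norms. The Möbius coordinate $t$ sending $(z_1,z_2,z_3)$ to $(0,1,\infty)$ has derivative of modulus $1$ at $z_1$ and $z_2$. After multiplying by unimodular constants, on $0<t<1$ we have $u_2\sim(1-t)^{a_2}$ as $t\to1$, and

$$u_1=t^{a_1}(1-t)^{a_2}\,{}_2F_1\Big(\tfrac{1-x_1-x_2-x_3}2,\tfrac{1-x_1-x_2+x_3}2;1-x_1;t\Big).$$

Expand $u_1$ in the Frobenius basis at $z_2$. By Gauss's formula, the coefficient of $u_2$ is

$$m_{12}=\frac{\Gamma(1-x_1)\,\Gamma(x_2)}{\prod_\pm\Gamma\big(\frac{1-x_1+x_2\pm x_3}2\big)}>0 .$$

That basis is orthogonal, since it consists of eigenvectors of a unitary operator with distinct eigenvalues. Hence $\langle u_1,u_2\rangle=m_{12}\|u_2\|^2$. Exchanging the indices, the same real number equals $m_{21}\|u_1\|^2$. So (10) becomes

$$c(x_1)\,m_{12}\,Z(\tilde x_1,x_2,x_3)=c(x_2)\,m_{21}\,Z(x_1,\tilde x_2,x_3).$$

This says that $S(\tilde x_1,x_2,x_3)=S(x_1,\tilde x_2,x_3)$, which is the claim on an open set of real parameters. Analytic continuation finishes the proof. ∎

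## 6. Proof of Theorem 2

Let $g(s)=\Gamma(s)/\Gamma(1-s)$. We use the following classical properties of $\Upsilon$, which come from those of $\Gamma_b$ [Ba]. It is entire, with zeros at $-jb-k/b$ and $Q+jb+k/b$ for integers $j,k\ge0$. The zero at $0$ is simple. It satisfies

$$\Upsilon(Q-s)=\Upsilon(s),\qquad \Upsilon(s+b)=g(bs)\,b^{1-2bs}\,\Upsilon(s),\qquad \Upsilon(s+\tfrac1b)=g(\tfrac sb)\,b^{2s/b-1}\,\Upsilon(s).$$

For bounded real $\sigma$ and $|t|\to\infty$, the Stirling–Barnes expansion gives

$$\log|\Upsilon(\sigma+it)|=-t^2\log|t|+\tfrac32t^2+O(\log|t|). \tag{11}$$

In particular, $U$ is even and has no zeros in $|\mathrm{Re}\,s|<\frac53$. Also $L$ is holomorphic and has no zeros in $|\mathrm{Re}\,x|<\frac23$. Since $b^2=\frac23$, the functional equations give

$$\Upsilon(-x/b)=g(1+x)\,g(\tfrac{3x}2)\,b^{x-2}\,\Upsilon(x/b),\qquad \Upsilon(\tilde x/b)=g(\tfrac{3x}2)\,b^{3x-1}\,\Upsilon(x/b),$$

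$$U(x_1+x_2\pm x_3)=g\big(\tfrac16+\tfrac{x_1+x_2\pm x_3}2\big)\,b^{2/3-x_1-x_2\mp x_3}\,U(\tilde x_1+\tilde x_2\mp x_3).$$

The first identity says that $L$ is even. The second says that $b^xL(x)/\Gamma(x)$ is invariant under $x\mapsto\tilde x$. The third shows that

$$\frac{b^{x_1+x_2}\,T(x_1,x_2,x_3)}{\prod_\pm\Gamma\big(\frac16+\frac{x_1+x_2\pm x_3}2\big)}$$

is invariant under $(x_1,x_2)\mapsto(\tilde x_1,\tilde x_2)$, because that substitution exchanges the other two factors of $T$.

Now set

$$f(x_1,x_2,x_3)=\frac{Z(x_1,x_2,x_3)\,L(x_1)L(x_2)L(x_3)}{T(x_1,x_2,x_3)} .$$

This function is holomorphic for $|\mathrm{Re}\,x_i|<\frac12$, symmetric, and even in each variable. By Proposition 9, it is invariant under $x\mapsto\tilde x$ applied to any two variables with real parts in $(\frac16,\frac12)$. We show that it is constant.

Fix real $x_1,x_2\in(\frac16,\frac12)$. Put $f_0(s)=f(x_1,x_2,s)$ and $f_1(s)=f(\tilde x_1,x_2,s)$. For $\frac16<\mathrm{Re}\,s<\frac12$,

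$$f_0(s)=f_1(s-\tfrac23),\qquad f_1(s)=f_0(s-\tfrac23).$$

So the functions $f_{j\bmod2}(s-\frac{2j}3)$, for $j\in\mathbb Z$, glue to an entire function of period $\frac43$.

Let $s=\sigma+it$ with $|\sigma|\le\frac13$ and $|t|$ large. By (2),

$$|Z(x_1,x_2,s)|\le C\,|n(s)|\,4^{\mathrm{Re}\,\lambda(s)}\le C'e^{\pi|t|}\,2^{3t^2/2}.$$

By (11) and Stirling's formula,

$$\left|\frac{\Upsilon(s/b)}{T(x_1,x_2,s)}\right|\le|t|^C\,2^{-3t^2/2},\qquad\left|\frac{\Gamma(s)}{\Gamma(1-3s/2)}\right|\le|t|^Ce^{\pi|t|/4}.$$

Hence $f_0$, and likewise $f_1$, is $O(|t|^Ce^{5\pi|t|/4})$ on this strip.

The nonconstant Fourier modes of period $\frac43$ are $e^{3\pi ijs/2}$ with $j\neq0$. Since $\frac54<\frac32$, moving the contour of integration towards $\pm i\infty$ shows that their coefficients vanish. So $f$ does not depend on its third variable. By analyticity and symmetry it is constant. Evaluating at $(\frac13,\frac13,\frac13)$, where $Z=1$, proves Theorem 2. ∎

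## 7. Proof of Theorem 1

Theorem 2 gives

$$\frac{Z(x,x,x)}{Z(x,x,\frac13)^{3/2}}=\mathsf C(x,x,x),$$

and the right side is continuous at $x=\frac12$. We show that the left side tends to $R/\sqrt2$ as $x\uparrow\frac12$.

Work on the lattice with $r_i=\frac14$. Let $m\in\{2,3\}$ and $N=\sum_{i\le m}(J_i-1)$. The points $z_1,\dots,z_m$ lie in one cluster, of either colour, exactly when $N=0$ and none of $\zeta_1,\dots,\zeta_m$ exists. Let $q_\delta$ be the probability that $\zeta_1$ does not exist. Then

$$p_m^\delta:=\mathbb P(N=0\mid\text{none of }\zeta_1,\dots,\zeta_m\text{ exists})=2P_m^\delta/q_\delta^m .$$

By RSW, $q_\delta\le C\pi_\delta$. So along a subsequence $p_m^\delta\to p_m>0$, and

$$p_3/p_2^{3/2}=R/\sqrt2. \tag{12}$$

**A small cutoff loop acts like a point.** We claim that for $\delta\ll s<\frac1{16}$ and any lattice loops $\ell_i\subset B(z_i,s)$ around $z_i$,

$$\big|\mathbb P(N=0\mid\zeta_i=\ell_i\text{ for }i\le m)-p_m^\delta\big|\le Cs^c. \tag{13}$$

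Given $\zeta_i=\ell_i$, the ring of hexagons bordering $\ell_i$ from outside has one colour, which is a fair coin. Say it is open. The hexagons further out are then independent fair coins, conditioned on the increasing event that the open cluster of the ring is not contained in $B_i$. The same description holds given that $\zeta_i$ does not exist, with the hexagon at $z_i$ in place of the ring. We use the same colour for both conditionings.

Sample the two conditioned configurations and an unconditioned one hexagon by hexagon, using common uniform variables. By FKG, a hexagon outside $B(z_i,2s)$ that is open in the unconditioned configuration is open in the other two. Reveal hexagons outwards until the innermost open circuit of the unconditioned configuration in $B_i\setminus B(z_i,2s)$ has been found, together with its interior. By RSW this circuit exists with probability at least $1-Cs^c$.

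Outside these circuits the two conditioned configurations have the same conditional law, so we may take them equal there. The loops counted by $N$ lie outside the circuits. This proves (13).

**As $x\uparrow\frac12$, small cutoff loops dominate.** Take $x_i=x\in(\frac13,\frac12)$ for $i\le m$, and write $n=n(x)$. The variables $Y_1,\dots,Y_m$ are independent and identically distributed, and $|n^N-\mathbf 1_{N=0}|\le n$. So (13) gives

$$\left|\frac{\mathbb E\prod_{i\le m}n^{J_i}Y_i}{(n\,\mathbb EY_1)^m}-p_m^\delta\right|\le n+Cs^c+m\,\frac{\mathbb E[Y_1;\ \zeta_1\not\subset B(z_1,s)]}{\mathbb EY_1}. \tag{14}$$

Suppose $\zeta_1\not\subset B(z_1,s)$ and $\mathrm{CR}(\zeta_1,z_1)<t<s$. Then both colours cross the annulus with radii $t$ and $s$. By FKG and (P1), this has probability at most $C(t/s)^{1/5}$. Since $Y_1\le\mathrm{CR}(\zeta_1,z_1)^{-5/48}$ and $\frac5{48}<\frac15$, the last numerator in (14) is at most $C(s)$, uniformly in $x$ and $\delta$.

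For the denominator, note that $\zeta_1$ has the same law in the plane as in $\mathbb D$. Since $n<1$, Lemma 4 in $\mathbb D$ gives $n\,\mathbb EY_1\ge1$ in the limit $\delta\to0$.

Let $\delta\to0$ in (14), using Lemma 3(b) for uniform integrability. The right side becomes at most $n+Cs^c+3C(s)\,n$. Now let $x\uparrow\frac12$, so that $n\to0$, and then let $s\to0$. By (1), we obtain

$$\frac{Z(x,x,x)}{(n\,\mathbb EY_1)^3}\longrightarrow p_3,\qquad\frac{Z(x,x,\frac13)}{(n\,\mathbb EY_1)^2}\longrightarrow p_2 .$$

With (12), this gives $R/\sqrt2=\mathsf C(\frac12,\frac12,\frac12)$. ∎
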